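\documentclass[10pt,a4paper]{article}

\usepackage{times}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsfonts,theorem}

\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newenvironment{pf}{\noindent\textit{Proof. }}{\hfill$\Box$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\begin{center}
{\LARGE Blair's Conjecture for Complete Manifolds\\[1mm] of Bounded Curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We study complete contact metric manifolds whose sectional curvature is nonpositive and bounded.
We show that there are none in dimension five or higher.
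No assumption on compactness, homogeneity or volume growth is made.
\end{abstract}

\section{Introduction}

Every contact form admits many associated Riemannian metrics, but their curvature is not arbitrary.
In dimension three there is a flat example, given by $\cos(2z)\,dx+\sin(2z)\,dy$ on Euclidean space.
In dimension five or higher an associated metric is never flat (\cite{Blair76}), and if its curvature is constant, the constant is one (\cite{Olszak}).
Blair conjectured that, apart from the flat three-dimensional case, every contact metric manifold has some positive sectional curvature (see \cite{BlairBook}).
In this article we prove the conjecture for complete manifolds of bounded curvature in all dimensions $2m+1\ge5$.\medskip

\noindent
The orbits of the Reeb field of an associated metric are geodesics.
Hence a theorem of Zeghib (\cite{Zeghib}) excludes closed examples of strictly negative curvature.
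The simply connected homogeneous case was settled by Lotta (\cite{Lotta}).
Krouglov proved the conjecture for a class of contact structures on closed $3$-manifolds, and he gave a local counterexample (\cite{Krouglov}), so some global hypothesis has to be part of the conjecture.
The question also matters in contact topology, because in dimension three a complete associated metric of nonpositive curvature forces universal tightness (\cite{EKM}).\medskip

\noindent
On a noncompact manifold the Reeb flow need not have any recurrent orbit, and in nonpositive curvature it need not be hyperbolic.
We therefore work with all pointed limits of the universal cover, which are introduced in section~\ref{limits}.
In section~\ref{leaves} we prove a maximum principle for the angle between a geodesic and the Reeb field.
It implies that the stable and unstable leaves of the flow do not branch.
In section~\ref{flats} we rotate the Reeb field inside families of parallel flat planes.
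A linking argument then shows that for $m\ge2$ every unstable leaf of every limit contains an orbit without bounded transversal variations.
In section~\ref{regular} we construct a leaf which contains no such orbit, and this contradiction gives the result (Theorem~\ref{main}).

\section{Contact metric manifolds and their limit spaces}\label{limits}

We first fix the notation, for details we refer to \cite[Chap.~4, 6 and 7]{BlairBook}.
A {\it contact metric manifold} is a Riemannian manifold $M$ of dimension $2m+1$ with a unit vector field $\xi$, its dual form $\eta$ and an endomorphism field $\varphi$ such that
\[
\varphi^2=-\id+\eta\otimes\xi,\qquad d\eta(Y,Z)=2\langle Y,\varphi Z\rangle .
\]
Here $d\eta(Y,Z)=Y\eta(Z)-Z\eta(Y)-\eta([Y,Z])$.
The endomorphism $BY=\nabla_Y\xi$ and its symmetric part $S$ satisfy
\begin{equation}\label{basic}
B=S-\varphi,\qquad S\xi=0,\qquad S\varphi=-\varphi S,\qquad \nabla_\xi\varphi=0 .
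\end{equation}
We write $\Phi_t$ for the flow of $\xi$.
Its orbits are geodesics, and $J(t)=d\Phi_tY$ solves $J'=BJ$.
Changing the signs of $\xi,\eta,\varphi$ gives another contact metric structure, so every statement below has a time-reversed version.\medskip

\noindent
Until Theorem~\ref{main} we assume that $M$ is complete and simply connected, with sectional curvature $-\Lambda\le K\le0$.
By the Riccati equation $\nabla_\xi B+B^2+R(\cdot,\xi)\xi=0$ and its transpose, the solutions of $J'=BJ$ and of $J'=B^TJ$ along an orbit are Jacobi fields.
Hence
\begin{equation}\label{convex}
|J| \mbox{ is convex}\qquad\mbox{and}\qquad (|J|^2)''\ge2|J'|^2 .
\end{equation}
In particular a bounded solution is parallel.
On $\xi^\perp$ the Riccati equation gives $\nabla_\xi S+S^2-\id\ge0$.
Adding the conjugate of this inequality by $\varphi$ we get $S^2\ge\id$ (compare \cite{Blair98}).
So there is an orthogonal splitting $\xi^\perp=H^+\oplus H^-$ with $S\ge\id$ on $H^+$ and $S\le-\id$ on $H^-$.
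Both bundles have rank $m$ since $\varphi$ interchanges them.\medskip

\noindent
The forms $\ast\eta$ and $\ast d\eta$ are constant multiples of $(d\eta)^m$ and $\eta\wedge(d\eta)^{m-1}$.
Therefore $\eta$ is a coclosed eigenform of the Hodge Laplacian, and $\nabla^*\nabla\eta$ is bounded.
On balls of a fixed radius $M$ has harmonic coordinates with uniform $W^{2,p}$-bounds on the metric, for any given $p<\infty$ (\cite{Anderson}).
Interior elliptic estimates then bound $\xi$ in $W^{2,p}$, hence in $C^{1,\alpha}$.
In particular $S$ and $\varphi$ are bounded and uniformly continuous.

By the Cheeger-Gromov compactness theorem, every sequence $(M,p_n)$ has a subsequence along which the metric and $\xi$ converge in the pointed $C^1$-topology.
Let $\HH$ be the class of all limits; it contains $M$.
Every sequence of pointed spaces from $\HH$ subconverges to a pointed space from $\HH$.
We pass to subsequences without further mention, and closed subsets converge in the pointed Hausdorff sense.

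Each $X\in\HH$ is a proper CAT(0) space.
We use the convexity of distance functions, the flat strip theorem and the product decomposition of parallel sets as in \cite[Chap.~II.2]{BH}, and $\partial X$ denotes the boundary at infinity.
The following facts pass from $M$ to $X$.
Geodesics are $C^2$-solutions of the geodesic equation.
They extend uniquely to lines and depend continuously on their initial vectors, also under convergence in $\HH$.
By the Jacobi field estimates for bounded curvature, any two geodesics $\sigma,\sigma':[0,\ell]\to X$ of speed at most $2$ satisfy
\begin{equation}\label{extrapol}
\max_{s\in[0,\ell]} d(\sigma(s),\sigma'(s))\;\le\; c_\ell\max_{s\in\{\ell/2,\,3\ell/4\}} d(\sigma(s),\sigma'(s)).
\end{equation}
The flow is $C^1$, and (\ref{basic}), (\ref{convex}) and the splitting $H^+\oplus H^-$ persist, with (\ref{convex}) in the sense of distributions.
Polarising the geodesic equation shows that flat strips are $C^2$ and that their coordinate fields are parallel.\medskip

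\noindent
For $p\in X\in\HH$ we define
\begin{eqnarray*}
E_p&=&\{Y\in\xi_p^\perp\;|\; d\Phi_tY \mbox{ is bounded for } t\le0\},\\
C_p&=&\{Y\in\xi_p^\perp\;|\; d\Phi_tY \mbox{ is bounded for } t\in\R\}.
\end{eqnarray*}
We set $k(p)=\dim C_p$, $N_p=E_p\cap C_p^\perp$, $\hat E=\R\xi\oplus E$ and $\hat C=\R\xi\oplus C$.
A point $p$ is called {\it regular} if $k(p)=0$.
For $v\in C_p$ the field $d\Phi_tv$ is parallel, so (\ref{basic}) gives
\begin{equation}\label{shear}
Bv=0,\qquad B\varphi v=2v,\qquad B^Tv=2\varphi v,\qquad B^T\varphi v=0 .
\end{equation}

\begin{lem}\label{linear}
$E$ is a continuous bundle of rank $m$, and $\hat E\cap H^-=0$.
The function $k$ is upper semicontinuous, and $C$ is continuous on any set where $k$ is constant.
The spaces $N_p$ are invariant under the flow, and $|d\Phi_tY|\to\infty$ as $t\to\infty$, uniformly on the unit sphere of $N_p$.
\end{lem}
\begin{pf}
By (\ref{convex}), $Y\in\xi^\perp$ lies in $E$ if and only if $|d\Phi_tY|$ is nondecreasing, and it lies in $C$ if and only if this function is constant.
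Both conditions are closed.
On $\hat E$ we have $\langle SY,Y\rangle\ge0$, so $\hat E\cap H^-=0$ and $\dim E_p\le m$.
Any limit of the spaces $d\Phi_T(H^+_{\Phi_{-T}p})$ as $T\to\infty$ lies in $E_p$, so $\dim E_p=m$.
This gives the continuity statements.

For $Y\in E_p$ and $v\in C_p$ the function $\langle d\Phi_tY,d\Phi_tv\rangle$ is affine by (\ref{shear}).
It is bounded for $t\le0$, hence constant, and so $N$ is invariant.
For $0\ne Y\in N_p$ the function $|d\Phi_tY|$ is nondecreasing and unbounded, and Dini's theorem gives the uniformity.
\end{pf}

\begin{lem}\label{strip}
Let an orbit bound a flat strip, and let $n$ be the inner unit normal of the strip along the orbit.
Then $n\in C\oplus\varphi C$.
If the strip is a union of orbits, then $n\in C$.
\end{lem}
\begin{pf}
Let $u$ be the parallel field on the strip which equals $\xi$ on the given orbit.
Since $B\xi=0$ we have $\nabla_u(\xi-u)=-B(\xi-u)$.
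Dividing by the distance from the orbit and passing to the limit, we see that the bounded field $Z=Bn$ solves $Z'=-BZ$ along the orbit.
As $\varphi B=-B^T\varphi$, the field $\varphi Z$ is a bounded solution of $J'=B^TJ$, so it is parallel.
Hence $Z$ is parallel and $BZ=0$, that is $Z\in C$.
By (\ref{shear}) the parallel field $n-\frac12\varphi Z$ lies in the kernel of $B$, so it belongs to $C$ as well.
For a strip of orbits we have $Z=0$.
\end{pf}

\noindent
The next lemma adapts the usual visibility argument for rank one geodesics (see \cite[Chap.~III.3]{Ballmann}) to varying spaces.

\begin{lem}\label{visible}
Let $Q\subset X\in\HH$ be closed and convex, and let $c$ be a ray in $Q$ with endpoint $\zeta$.
Assume that $(X,Q,c(\cdot+t_n))\to(X',Q',c')$ for some $t_n\to\infty$, and that the line $c'$ bounds no flat half-plane in $Q'$.
Let $c_j$ be rays or lines in $Q$ from points $z_j\in Q\cup\partial Q$ to $\zeta$, with $z_j\to\omega\in\partial Q\setminus\{\zeta\}$.
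Then all $c_j$ meet a fixed compact set.
\end{lem}
\begin{pf}
The angle $\angle_{c(t)}(\omega,\zeta)$ is positive and nondecreasing in $t$.
Suppose that its limit is smaller than $\pi$.
Then the rays to $\omega$ converge to mutually asymptotic rays in $Q'$ which leave $c'$ at a constant angle in $(0,\pi)$.
These rays fill a flat half-plane (\cite[Prop.~II.9.3]{BH}).
So the limit is $\pi$.

Set $p_n=c(t_n)$.
If the claim fails, we find $j=j(n)$ with $d(p_n,c_j)\to\infty$ and $\angle_{p_n}(z_j,\zeta)\to\pi$.
Let $q_n$ be the point of $c_j$ nearest to $p_n$.
The angles $\angle_{p_n}(q_n,\zeta)$ and $\angle_{p_n}(q_n,z_j)$ are at most $\pi/2$.
Hence the segments $[p_n,q_n]$ converge to a ray $\sigma\subset Q'$ orthogonal to $c'$.

Let $b_n$ be the sum of the Busemann function of $\zeta$ and the Busemann or distance function of $z_j$, normalised by $b_n(p_n)=0$.
It is convex and attains its minimum on $c_j$, so $b_n\le0$ on $[p_n,q_n]$.
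The $b_n$ converge to the sum of the two Busemann functions of $c'$.
This sum is nonnegative and vanishes exactly on the lines parallel to $c'$.
Thus $\sigma$ and $c'$ span a flat half-plane in $Q'$, a contradiction.
\end{pf}

\section{Shadowing and the leaves of the Reeb flow}\label{leaves}

For a unit speed geodesic $c$ we denote by $\theta(t)$ the angle between $\dot c(t)$ and $\xi$.
Points $p,q$ are {\it forward asymptotic} if $d(\Phi_tp,\Phi_tq)$ is bounded for $t\ge0$, or equivalently nonincreasing.
This relation is preserved under limits in $\HH$.
The proof of the following lemma uses Wa\.zewski's retract principle (see \cite{Conley}).

\begin{lem}\label{shadow}
There are positive constants $\eps_0,c_0,\delta_1,\delta_2$ such that the following holds in every $X\in\HH$.
\begin{itemize}
\item[(a)] Let $c:[a,b]\to X$ be a unit speed geodesic with $\theta<\eps_0$, and set $\vartheta=\theta(a)+\theta(b)$.
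Then $\theta\le c_0\vartheta$ on $[a,b]$.
There is an orbit segment at Hausdorff distance at most $2\vartheta$ from $c$ which starts within $2\vartheta$ of $c(a)$ and ends within $2\vartheta$ of $c(b)$.
\item[(b)] No two points of the disc $D^+(q)=\exp_q\{Y\in H_q^+\,|\;|Y|\le\delta_2\}$ are forward asymptotic.
If $d(p,q)\le\delta_1$, then $D^+(q)$ contains a point $\beta^+(p,q)$ which is forward asymptotic to $p$.
This point depends continuously on $p$ and $q$, also under convergence in $\HH$.
\end{itemize}
\end{lem}
\begin{pf}
We first work in $M$.
Extend $c$ to a line.
For a point $y$ let $c(\tau)$ be its foot point, write $y=\exp_{c(\tau)}Y$ and set $\rho=|Y|$.
Let $Y^\pm$ be the components of $Y$ in $H^\pm$, and trivialise $H^+$ along $c$.
The function $\rho$ is convex along orbits.
Integrating along the perpendicular $\sigma$ from $c(\tau)$ to $y$ we get
\begin{equation}\label{firstvar}
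\xi\rho=\langle\xi,\dot\sigma(0)\rangle+\int_0^\rho\langle S\dot\sigma,\dot\sigma\rangle
=\langle\xi,\dot\sigma(0)\rangle+\frac{\langle SY,Y\rangle}{\rho}+o(\rho),
\end{equation}
with a uniform error term.
The first summand has modulus at most $\theta=\theta(\tau)$.
So there is $\delta>0$ such that for $\theta,\rho\le\delta$ we have $\xi\tau\ge\frac12$ and, if $\rho>0$,
\begin{equation}\label{cones}
Y^+=0\;\Rightarrow\;\xi\rho\le\theta-\tfrac12\rho,\qquad\qquad
Y^-=0\;\Rightarrow\;\xi\rho\ge\tfrac12\rho-\theta .
\end{equation}

Assume that $\theta\le\eps<\delta/4$ on $[a,b]$.
Let $D$ be a closed $m$-disc in $\{\rho<\delta,\ a\le\tau<b\}$ such that $\rho>2\eps$ and $\xi\rho>0$ on $\partial D$, and such that $Y^+:\partial D\to\R^m\setminus\{0\}$ has nonzero degree.
We claim that some orbit starting in $D$ stays in $\{\rho<\delta\}$ until $\tau=b$, and has $Y^+=0$ at that moment.

To see this, stop each orbit when $\rho=\delta$ or $\tau=b$.
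By convexity $\xi\rho>0$ in the first case, so the stopping point is a continuous function on $D$.
Along the orbits starting in $\partial D$ we have $\rho>2\eps$ and $\xi\rho>0$, hence $Y^+\ne0$ by (\ref{cones}).
So the value of $Y^+$ at the stopping point has nonzero degree on $\partial D$, and it vanishes for some point of $D$.
By (\ref{cones}) this orbit does not stop on $\{\rho=\delta\}$, which proves the claim.

For (a) take $\eps_0=\delta/5$ and $D=\{\tau=a,\ Y^-=0,\ \rho\le\delta/2\}$.
Let $\rho_a,\rho_b$ be the values of $\rho$ at the ends of the resulting orbit segment.
Convexity and (\ref{cones}) give $\frac12\rho_a-\theta(a)\le\theta(b)-\frac12\rho_b$.
Hence $\rho\le2\vartheta$ on the whole segment, while $\tau$ increases from $a$ to $b$.
If $b-a\ge1$, this implies $\theta\le c_0\vartheta$, because $\xi$ is Lipschitz and the direction of a geodesic of length about $\frac12$ is a Lipschitz function of its endpoints.
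If $b-a\le1$, we apply Gronwall's lemma to $\nabla_{\dot c}(\dot c-\xi)=-B(\dot c-\xi)$.

For (b) choose $\delta_1\ll\delta_2\ll\delta$.
The geodesic between two points $y,y'\in D^+(q)$ is almost tangent to $H^+$.
As in (\ref{firstvar}) it follows that $\frac{d}{dt}d(\Phi_ty,\Phi_ty')\ge\frac12d(y,y')$ at $t=0$, so $y$ and $y'$ are not forward asymptotic.
Now let $c$ be the orbit of $p$.
By (\ref{firstvar}) the claim applies to $D=D^+(q)$ with $\eps=0$ and any large $b$.
Letting $b\to\infty$ we obtain $\beta^+(p,q)$.

All these estimates and existence statements pass to the limit spaces.
Continuity of $\beta^+$ follows from uniqueness.
\end{pf}

\noindent
The {\it forward leaf} $L^+(p)$ is the path component of $p$ in the set of points forward asymptotic to $p$.
By time reversal we obtain $D^-(q)$, $\beta^-(p,q)$ and the {\it backward leaf} $L^-(p)$.

\begin{prop}\label{leaf}
There is a constant $A$ such that the following holds in $\HH$.
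\begin{itemize}
\item[(a)] If $d(p,q)\le\delta_1$, then $\beta^+(p,q)\in L^+(p)$.
If moreover $p,q$ are forward asymptotic, then $q\in L^+(p)$.
\item[(b)] If $q\in L^+(p)$ and $T\ge1+A\,d(p,q)$, then $\theta\le4c_0\,d(p,q)/T$ on the segment $[p,\Phi_Tq]$.
\item[(c)] Let $(X_n,p_n)\to(X,p)$.
Then every point of $L^+(p)$ is a limit of points $q_n\in L^+(p_n)$, and every limit of such points lies in $L^+(p)$.
\end{itemize}
\end{prop}
\begin{pf}
For (a) use the path $\beta^+(p,q')$ with $q'\in[p,q]$.
If $p,q$ are forward asymptotic, then $\beta^+(p,q)=q$.

For (b) note that $d(\Phi_Tp,\Phi_Tq)\le d(p,q)$.
By triangle comparison $\theta\le2d(p,q)/T$ at both ends of $[p,\Phi_Tq]$.
Choose $A\ge2$ with $4c_0/A\le\eps_0/2$.
By Lemma~\ref{shadow} the maximum of $\theta$ on the segment is then either at most $4c_0d(p,q)/T\le\eps_0/2$, or at least $\eps_0$.
This maximum is continuous on the connected set of admissible pairs $(q,T)$, and it vanishes for $q=p$.
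So the first alternative always holds.

The first statement in (c) follows by joining $p$ to the given point by a chain in $L^+(p)$ with steps shorter than $\delta_1$, and using the continuity of $\beta^+$ at each step.

For the second statement we observe that there is $\eps_1>0$ with the following property.
If $L$ is a forward leaf whose orbits end in $\zeta$, and if $d(z,L)=\delta_1/2$, then the angle at $z$ between $\xi$ and the ray to $\zeta$ is at least $\eps_1$.
Otherwise we find counterexamples $z_n,L_n$ with angles tending to zero, and points $y_n\in L_n$ with $d(y_n,z_n)\le\delta_1$.
Their limits $y,z$ are forward asymptotic.
So $L_n\ni\beta^+(y_n,z_n)\to z$, which contradicts $d(z_n,L_n)=\delta_1/2$.

Now let $L^+(p_n)\ni q_n\to q$.
Then the orbits of $p$ and $q$ have a common endpoint $\zeta$, and the estimate in (b) holds for $p,q$ and all large $T$.
The angle between the segment $[p,\Phi_Tq]$ and the rays to $\zeta$ is nondecreasing along the segment, and at its end it equals $\theta$.
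So for large $T$ the angle between $\xi$ and these rays is less than $\eps_1$ on the whole segment.
The segment therefore stays within $\delta_1/2$ of $L^+(p)$, and (a) gives $\Phi_Tq\in L^+(p)$.
\end{pf}

\noindent
By (a) and (c), leaves are closed, and among pairs of forward asymptotic points the property of lying in one leaf is both open and closed.
This holds also under convergence in $\HH$.
Along a continuous path of such pairs it thus holds everywhere or nowhere.
We refer to these facts as the {\it continuation principle}.

Let $P(p)$ be the union of the orbits in $L^+(p)$ which are parallel to the orbit of $p$.

\begin{cor}\label{parallel}
The set $P(p)$ is closed and convex, and it is also the union of the orbits in $L^-(p)$ parallel to the orbit of $p$.
Geodesics in $P(p)$ are tangent to $\hat C$.
If $(X_n,p_n)\to(X,p)$, then every limit of points of $P(p_n)$ lies in $P(p)$.
\end{cor}
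\begin{pf}
Let $z$ be an interior point of the flat strip between two orbits in $P(p)$.
There are arbitrarily long segments through $z$ from the first orbit to the second, in the direction of the flow.
By Prop.~\ref{leaf}(b), $\theta\to0$ on these segments.
So $\xi(z)$ is the direction of the strip, and the strip is a union of parallel orbits.
Hence it lies in one forward leaf and in one backward leaf.
The remaining assertions follow from time reversal, Lemma~\ref{strip} and Prop.~\ref{leaf}(c).
\end{pf}

\section{Parallel orbits and flat planes}\label{flats}

By a {\it Reeb flat} we mean an isometrically embedded Euclidean plane $F\subset X\in\HH$ which is a union of orbits.
It lies in one of the sets $P(p)$, which we denote by $P(F)$.
If $F$ is oriented, let $e_\alpha(F)\in\partial F$ be the endpoint of the direction obtained by rotating $\xi$ through the angle $\alpha$.

\begin{lem}\label{turn}
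For every oriented Reeb flat $F$ there are Reeb flats $F_\alpha$, $\alpha\in\R$, parallel to $F$, such that $F_0=F$, the orbits in $F_\alpha$ end in $e_\alpha(F)$, and $d(F_\alpha,F_{\alpha'})\le4|\alpha-\alpha'|$.
\end{lem}
\begin{pf}
Let $|\alpha|<\min(\eps_0,\delta_1/8)$, and consider the lines in $F$ with endpoint $e_\alpha(F)$.
Applying Lemma~\ref{shadow}(a) to longer and longer segments, we find for each of them a parallel orbit with the same endpoint, at distance at most $4|\alpha|$.
The orbits belonging to nearby lines lie in one leaf by Prop.~\ref{leaf}(a).
So all of them lie in one set $P'=P(p')$.

The distance from the convex set $P'$ is bounded on $F$, hence constant.
The projection of $F$ to $P'$ is therefore a flat parallel to $F$, at distance at most $4|\alpha|$.
Its lines with endpoint $e_\alpha(F)$ lie in $P'$, so they are orbits.
We iterate this step, let the step size tend to zero and apply the Arzel\`a-Ascoli theorem.
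\end{pf}

\noindent
We call $(F_\alpha)$ a {\it turning} of $F$.
By the continuation principle the set $P_\alpha(F)=P(F_\alpha)$ does not depend on the choice of the turning.
If oriented Reeb flats converge, then their turnings subconverge to a turning of the limit.
We say that $F$ is {\it twisted} if
\[
P_\pi(F)\ne P_{-\pi}(F).
\]
This property is independent of the orientation and of the direction of time.
By the continuation principle it is inherited by all $F_\alpha$ and by limits in $\HH$.
The horizontal planes in the flat example of the introduction are twisted.

\begin{prop}\label{link}
Let $P=P(p)$.
Assume that $k$ is equal to a constant $k_0\ge1$ on $P$, and that $\exp_q(\hat C_q)\subset P$ for all $q\in P$.
Then $k_0=1$ and $P$ is a twisted Reeb flat.
\end{prop}
\begin{pf}
Let $\Sigma\cong S^{k_0-1}$ be the unit sphere of $C_p$.
For $v\in\Sigma$ let $F^v\subset P$ be the Reeb flat through $p$ spanned and oriented by $(\xi,v)$.
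All orbits in the sets $P_\pi(F^v)$ are antiparallel to the orbit of $p$.
By the continuation principle $P_\pi(F^v)$ is therefore locally constant in $v$.
If $k_0=1$, then $P=F^v$ and $P_\pi(F^{-v})=P_{-\pi}(F^v)$.
So if the proposition fails, $P_\pi(F^v)$ is independent of $v$.
We assume this.

Let $Z=\R\times Z_1$ be the union of all lines parallel to the orbit of $p$, and let $u$ be the unit field along these lines.
For $z\in Z\setminus P$ let $\bar z$ be its foot point in $P$, and let $n(z)$ be the initial direction of $[\bar z,z]$.
It is orthogonal to $\hat C$, so $n(z)\in\varphi C$ by Lemma~\ref{strip}.
Here we use that $C\perp\varphi C$, which follows from (\ref{shear}).
The bundle $\varphi C$ is trivial over the contractible set $P$, so $n$ defines a continuous map $Z\setminus P\to S^{k_0-1}$.

For $v\in\Sigma$ and $0<\alpha\le\pi$ we set
\[
\mathcal A(v,\alpha)=\{z\in P_\alpha(F^v)\cap Z\;|\;d(z,p)\le4\alpha\}.
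\]
These sets are nonempty, compact, convex and disjoint from $P$.
By Cor.~\ref{parallel} the graph of $\mathcal A$ is closed.
At $z\in\mathcal A(v,\alpha)$ we have $\xi=\cos\alpha\,u+\sin\alpha\,v_z$, where $v_z$ is the unit vector asymptotic to $v$.
On the other hand $\xi-u$ vanishes at $\bar z$, and $u$ is parallel along $[\bar z,z]$.
With $r=d(z,\bar z)\le4\alpha$ and (\ref{shear}) we get
\[
\alpha v+o(\alpha)\;=\;r\,Bn(z)\;=\;-2r\,\varphi\,n(z)\qquad\mbox{for }\alpha\to0,
\]
uniformly in $v$ and $z$.
So we can fix $\alpha_0>0$ such that $n$ is close to $\varphi v$ on $\mathcal A(v,\alpha_0)$ for every $v$.

Next we choose an approximate selection of $\mathcal A$ in the manner of Cellina (see \cite[Chap.~1]{AubinCellina}).
Let $\eps>0$.
Each $s\in\Sigma\times[\alpha_0,\pi]$ has a neighbourhood of diameter less than $\eps$ on which all values of $\mathcal A$ lie in the $\eps$-neighbourhood of $\mathcal A(s)$ in $Z$.
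The latter set is convex.
Take a triangulation subordinate to this cover, choose points of $\mathcal A$ at the vertices, and extend over the simplices by geodesic coning.
This gives a continuous map $f:\Sigma\times[\alpha_0,\pi]\to Z$ whose graph lies within $2\eps$ of the compact graph of $\mathcal A$.

For small $\eps$ the map $f$ avoids $P$, and $n\circ f(\cdot,\alpha_0)$ is homotopic to the homeomorphism $v\mapsto\varphi v$.
But $f(\cdot,\pi)$ takes values in a small convex neighbourhood of the set $\mathcal A(v,\pi)$, which does not depend on $v$.
So $n\circ f(\cdot,\pi)$ is homotopic to a constant map, a contradiction.
\end{pf}

\noindent
The next two statements show that twisted flats are isolated.

\begin{lem}\label{noray}
If $F$ is twisted, then $P(F)$ contains no ray which starts on $F$ and is orthogonal to it.
\end{lem}
\begin{pf}
Write $P(F)=\R\times Q$ and $F=\R\times\gamma$, where the first factor is the direction of the orbits.
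For an oriented line $\lambda\subset Q$ we orient $\R\times\lambda$ by $(\xi,\dot\lambda)$ and set $\Pi(\lambda)=P_\pi(\R\times\lambda)$.
Then $\R\times\lambda$ is twisted if and only if $\Pi(\lambda)\ne\Pi(\bar\lambda)$, where $\bar\lambda$ is the reversed line.

If $\lambda$ and $\lambda'$ have the same forward endpoint, then $e_\alpha(\R\times\lambda)=e_\alpha(\R\times\lambda')$ for $0\le\alpha\le\pi$.
The continuation principle, applied to the two turnings, gives $\Pi(\lambda)=\Pi(\lambda')$.
Using backward leaves we get the same conclusion if the backward endpoints agree.

It follows that $\gamma$ bounds no flat half-plane in $Q$.
Indeed, all lines parallel to $\gamma$ in such a half-plane would give twisted flats.
Moving the base point far into the half-plane, we would obtain in the limit a flat plane in the factor $Q$ containing a line $\lambda$ with $\Pi(\lambda)\ne\Pi(\bar\lambda)$.
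But in a plane $\lambda$ can be rotated into $\bar\lambda$, and $\Pi$ is locally constant by the continuation principle.

This argument applies to all twisted flats in $\HH$, in particular to the limits of $F$.
So Lemma~\ref{visible} applies to both ends $\gamma^\pm$ of $\gamma$.
A ray as in the statement gives a third point $\omega\in\partial Q$.
By the lemma there are lines in $Q$ from $\omega$ to $\gamma^+$ and from $\omega$ to $\gamma^-$.
Denoting lines by their endpoints, we obtain
\[
\Pi(\gamma^-,\gamma^+)=\Pi(\omega,\gamma^+)=\Pi(\omega,\gamma^-)=\Pi(\gamma^+,\gamma^-),
\]
so $F$ is not twisted.
\end{pf}

\begin{prop}\label{isolated}
Let $F,F'$ be Reeb flats in the same forward leaf or in the same backward leaf.
If $F$ is twisted, then $F'\subset P(F)$.
\end{prop}
\begin{pf}
We treat forward leaves.
Let $\rho$ be the distance from $F$, which is a convex function on $F'$.
The directions in $F'$ along which $\rho$ is bounded are those with endpoint in $\partial F$.
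They form a closed convex cone containing $\xi$.
If it contains $-\xi$, then the orbits in $F'$ are parallel to those in $F$, and we are done.

Otherwise there is $\alpha_1\in[0,\pi)$ such that $e_\alpha(F')$ lies in $\partial F$ for $0\le\alpha\le\alpha_1$, but not for slightly larger $\alpha$.
The angular metrics of $\partial F$ and $\partial F'$ are both induced from $\partial X$.
So for a suitable orientation of $F$ we have $e_\alpha(F)=e_\alpha(F')$ on $[0,\alpha_1]$.
By the continuation principle $F_{\alpha_1}$ and $F'_{\alpha_1}$ lie in one forward leaf.
Replacing $F,F'$ by these flats, we may assume $\alpha_1=0$.

Fix $q\in F'$ and $r>\rho(q)$.
For large $n$ let $q_n$ be the first point with $\rho=r$ on the ray from $q$ to $e_{1/n}(F')$.
Since $\rho\le\rho(q)$ on the forward orbit of $q$, we have $d(q,q_n)\to\infty$.
Take a limit with base points $q_n$.
We obtain a twisted flat $F_\infty$ and a point $q_\infty$ at distance $r$ from it.
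They lie in one forward leaf by Prop.~\ref{leaf}(c).
The segments $[q_n,q]$ converge to the backward orbit of $q_\infty$, which thus stays within distance $r$ of $F_\infty$.
Hence $q_\infty\in P(F_\infty)$.

So $P(F_\infty)$ contains a segment of length $r$ orthogonal to $F_\infty$.
A second limit $r\to\infty$, based at the foot points, contradicts Lemma~\ref{noray}.
\end{pf}

\noindent
It remains to verify the hypothesis of Prop.~\ref{link}.
The statement we need is an analogue of the completeness of nullity foliations (\cite{Ferus}).
The proof uses convexity only, because the limit metrics need not be smooth.

\begin{prop}\label{complete}
Let $L$ be a backward leaf, let $k_0$ be the minimum of $k$ on $L$, and let $O\subset L$ be the relatively open set where $k=k_0$.
Then the tangent cone of $L$ at every point is $\hat E$.
For $p\in O$ we have $P(p)\subset O$ and $\exp_p(\hat C_p)\subset P(p)$.
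\end{prop}
\begin{pf}
The distance between two points of $L$ is nondecreasing under the flow.
Hence every limit of rescaled chords of $L$ which shrink to a point lies in $\hat E$.
Conversely, let $p\in L$ and $Y\in\hat E_p$.
Set $q_r=\exp_p(rY)$ and $y_r=\beta^-(p,q_r)\in L$.
Then $d(y_r,q_r)=o(r)$.
Otherwise the rescaled chords from $p$ to $y_r$ would have a limit $aY+Y'$ with $0\ne Y'\in H^-$, contradicting Lemma~\ref{linear}.
This proves the first assertion.\medskip

\noindent
By Nagumo's theorem, a continuous vector field on a locally compact subset of Euclidean space, with values in the tangent cones, has local integral curves in that subset (\cite[Chap.~4]{AubinCellina}).
So for $q\in O$ every vector of $\hat C_q$ is the initial velocity of a $C^1$-curve in $O$ tangent to $\hat C$.
The flow preserves the length of such a curve, so the curve lies in $P(q)$.

Choose $r>0$ such that all points of $L$ within distance $r$ of $q$ belong to $O$.
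We claim that every segment $[x,q]\subset P(q)$ with $x\ne q$ extends beyond $q$ by the length $r$ inside $P(q)$.
For $\eps>0$ maximise $d(x,z)$ on the compact set
\[
\{z\in P(q)\;|\;d(q,z)\le r,\quad d(x,z)\ge d(x,q)+(1-\eps)\,d(q,z)\}.
\]
At a maximum we have $d(q,z)=r$, since otherwise we could move on from $z$ along one of the above curves, in the direction of $[x,z]$.
Letting $\eps\to0$ gives the claim.
We apply it also to short chords of these curves and pass to the limit.
It follows that a geodesic which starts at $q\in O$ tangent to $\hat C$ remains in $P(q)$ at least until it reaches a point of $L\setminus O$.\medskip

\noindent
It remains to show that $P=P(p)$ lies in $O$.
If not, there is a unit speed geodesic $\sigma:[0,\ell]\to P$ with $\sigma(0)\notin O$ and $\sigma((0,\ell])\subset O$.
Since $E$ is continuous and $k(\sigma(0))>k_0$, there are unit vectors in $N_{\sigma(a)}$, for a sequence $a\to0$, which converge to a vector of $C_{\sigma(0)}$.
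Given $T$, we can therefore choose $a\in(0,\ell/4)$ and a unit vector $Y\in N_{\sigma(a)}$ with $|d\Phi_TY|<2$.

Take points $y_r\in O$ at distance $o(r)$ from $\exp(rY)$.
Let $\sigma_r$ be geodesics with $\sigma_r(a)=y_r$ and $\hat C\ni\dot\sigma_r(a)\to\dot\sigma(a)$.
They converge to $\sigma$ as $r\to0$.
So for small $r$ we have $\sigma_r([a,\ell])\subset P(y_r)\cap O$, and the function
\[
f(s,t)=d(\Phi_t\sigma_r(s),P)
\]
is convex on $[a,\ell]\times\R$.
Let $\Delta=\max_sf(s,0)$.
Since $Y\perp\hat C$, we have $\Delta\ge r/2$ and $f(a,T)\le2r\le4\Delta$ for small $r$.
By convexity $f(s,T/4)\le4\Delta$ for $s\in\{\ell/2,3\ell/4\}$.

For these two values of $s$, consider the perpendicular from $\Phi_{T/4}\sigma_r(s)$ to $P$.
It is a chord of $L$ orthogonal to $\hat C$, so its limit directions as $r\to0$ lie in $N$.
Let $\mu(T)$ be the larger of the norms of $d\Phi_{-T/4}|_N$ at the two points $\Phi_{T/4}\sigma(s)$.
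Flowing back we get $f(s,0)\le8\mu(T)\Delta$ for small $r$.

The geodesic through the foot points of $\sigma_r(\ell/2)$ and $\sigma_r(3\ell/4)$ in $P$ also converges to $\sigma$, so it lies in $P$ on $[a,\ell]$.
Comparing it with $\sigma_r$ by (\ref{extrapol}) gives $0<\Delta\le8c_\ell\,\mu(T)\Delta$.
But $\mu(T)\to0$ for $T\to\infty$ by Lemma~\ref{linear}, a contradiction.
\end{pf}

\begin{cor}\label{someregular}
If $m\ge2$, then every backward leaf in every $X\in\HH$ contains a regular point.
\end{cor}
\begin{pf}
Suppose that $k_0\ge1$ in Prop.~\ref{complete}.
By Prop.~\ref{link} each $P(p)$ with $p\in O$ is a twisted Reeb flat.
By Prop.~\ref{isolated} all these flats coincide, so $O$ is a plane.
But the tangent cones of $O$ have dimension $m+1\ge3$.
\end{pf}

\section{Regular orbits and Blair's conjecture}\label{regular}

We return to the smooth manifold $M$.
Let $\RR$ be the set of all $x\in M$ such that, for some $t_n\to\infty$, the sequence $(M,\Phi_{t_n}x)$ converges to a space with a regular base point.
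We compare the spheres at infinity of nearby leaves, an idea which goes back to Zeghib's work in negative curvature (\cite{Zeghib}).
Here Prop.~\ref{leaf} takes the place of uniform hyperbolicity.

\begin{prop}\label{rare}
Every $x\in\RR$ has a neighbourhood in which all points of $\RR$ are forward asymptotic to $x$.
In particular $\RR$ is nowhere dense.
\end{prop}
\begin{pf}
Let $\zeta$ be the forward endpoint of the orbit of $x$.
Let $\OO$ be the set of all orbits ending in $\zeta$, as a subspace of the space of lines.
We write $e$ for the map which assigns to an orbit its backward endpoint.

For any line $\sigma$ ending in $\zeta$ the distance $d(\Phi_tx,\sigma)$ decreases to zero.
Otherwise the regular limit orbit would bound a flat strip, contradicting Lemma~\ref{strip}.
Consequently
\begin{equation}\label{unique}
\mbox{each point of $\partial M$ is joined to $\zeta$ by at most one line.}
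\end{equation}
So $e:\OO\to\partial M\setminus\{\zeta\}$ is injective, and by Lemma~\ref{visible} it is proper.
By Prop.~\ref{leaf}(a) all orbits in $\OO$ lie in $L^+(x)$, so $\OO$ is connected.

Let $y\in L^+(x)$.
The points $\Phi_t\exp_qY$ with $q\in D^-(y)$ and $Y\in H_q^+$ give smooth coordinates $(q,Y,t)$ near $y$.
By Lemma~\ref{shadow}(b) the map $q\mapsto\beta^+(y,q)$ is therefore a chart for $\OO$, and $\OO$ is a topological $m$-manifold.
On this chart the map $\beta^-(\cdot,y)$ to $D^-(y)$ is injective, since it preserves $e$.
By invariance of domain its image is a neighbourhood of $y$ in $D^-(y)$.
Hence:
\begin{equation}\label{product}
\mbox{if $z_n\to y\in L^+(x)$, then for large $n$ there are $y_n\in L^-(z_n)\cap L^+(x)$ with $y_n\to y$.}
\end{equation}

The manifold $\OO$ is not compact.
Otherwise, by Dini's theorem, all its orbits would pass within $\delta_1$ of one point $q=\Phi_tx$.
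Then $e(\OO)\subset e(D^-(q))$, and the closed $m$-manifold $\OO$ would embed in an $m$-disc.\medskip

\noindent
Now let $x'\in\RR$ be so close to $x$ that $L^-(x')$ meets $L^+(x)$.
Define $\zeta'$ and $\OO'$ accordingly, and suppose that $\zeta'\ne\zeta$.
We claim that $\zeta'\in e(\OO)$.

Assume the contrary.
Let $G\subset\OO$ be the nonempty set of orbits whose backward leaf contains an orbit of $\OO'$.
It is open by Prop.~\ref{leaf}(c) and by (\ref{product}) for $x'$.
If orbits of $G$ converge in $\OO$, then the corresponding orbits of $\OO'$ subconverge, because $e:\OO'\to\partial M\setminus\{\zeta'\}$ is proper.
By Prop.~\ref{leaf}(c) the two limits lie in one backward leaf.
So $G$ is closed, and $G=\OO$.

Thus $e(\OO)\subset e(\OO')$.
The induced injection $\OO\to\OO'$ is continuous, so its image $U$ is open.
The set $e(\OO)\cup\{\zeta\}$ is compact and does not contain $\zeta'$.
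Its preimage in $\OO'$ is therefore compact, and it consists of $U$ and at most one further point.
This is impossible, since a nonempty relatively compact open subset of a connected noncompact manifold has at least two boundary points.

So some orbit runs from $\zeta'$ to $\zeta$.
By symmetry some orbit runs from $\zeta$ to $\zeta'$.
By (\ref{unique}) they traverse the same line in opposite directions, which is absurd.
Hence $\zeta'=\zeta$.
Finally, the set of points forward asymptotic to $x$ is closed, and by Lemma~\ref{shadow}(b) it has no interior.
\end{pf}

\begin{prop}\label{noregular}
Some $X\in\HH$ has a backward leaf without regular points.
\end{prop}
\begin{pf}
For $j\in\mathbb N$ we set
\[
w_j(p)=\min\big\{\max(|d\Phi_jY|,|d\Phi_{-j}Y|)\;\big|\;Y\in\xi_p^\perp,\ |Y|=1\big\}.
\]
These functions are continuous under convergence in $\HH$.
By (\ref{convex}) they are nondecreasing in $j$, and $p$ is regular if and only if $w_j(p)>2$ for some $j$.
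At a point which is not regular all $w_j$ are equal to $1$.

Fix $j$.
For $x\notin\RR$ we have $w_j(\Phi_tx)\le2$ for all large $t$.
By Prop.~\ref{rare} and Baire's theorem there are a nonempty open set $U\subset M$ and a number $t_0$ such that $w_j\le2$ on $\Phi_tU$ for all $t\ge t_0$.
Choose $x\in U$, and let $(X_j,o_j)$ be a limit of $(M,\Phi_{t_n}x)$ with $t_n\to\infty$.
We claim that $w_j\le2$ on $L^-(o_j)$.

Let $y:[0,1]\to L^-(o_j)$ be a path starting at $o_j$.
Approximate it by paths $y_n$ in $M$ starting at $\Phi_{t_n}x$, and consider the segments $[x,y_n(s)]$.
At their initial point $\theta\to0$, because the paths $y_n$ have bounded diameter.
Seen from their final points the segments converge to the backward orbits of the points $y(s)$, so $\theta\to0$ there as well.
Both limits are uniform in $s$.
For $s=0$ we have $\theta\equiv0$.
As in the proof of Prop.~\ref{leaf}(b) it follows that $\theta<\eps_0$ on all these segments when $n$ is large.

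Lemma~\ref{shadow}(a) now gives orbit segments whose lengths tend to infinity, whose initial points tend to $x$ and whose final points tend to $y(1)$.
For large $n$ they start in $U$.
Hence $w_j(y(1))\le2$, as claimed.

Finally let $(X_j,o_j)\to(X,o)$.
By Prop.~\ref{leaf}(c) every point of $L^-(o)$ is a limit of points of $L^-(o_j)$.
So $w_i\le2$ on $L^-(o)$ for every $i$.
\end{pf}

\begin{thm}\label{main}
There is no complete contact metric manifold of dimension $2m+1\ge5$ whose sectional curvature satisfies $-\Lambda\le K\le0$ for some constant $\Lambda$.
\end{thm}
\begin{pf}
The universal cover of such a manifold satisfies our standing assumptions with $m\ge2$.
Then Cor.~\ref{someregular} contradicts Prop.~\ref{noregular}.
\end{pf}

\begin{cor}\label{scalar}
Let $M$ be a complete contact metric manifold of dimension at least five whose scalar curvature is bounded below.
Then some sectional curvature of $M$ is positive.
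\end{cor}
\begin{pf}
If $K\le0$, then every sectional curvature is at least half the scalar curvature, and Theorem~\ref{main} applies.
\end{pf}

\noindent
Corollary~\ref{scalar} covers all closed and all homogeneous contact metric manifolds of dimension at least five.
In these dimensions it thus contains Lotta's theorem (\cite{Lotta}) and the negatively curved closed case which follows from \cite{Zeghib}.\medskip

\noindent
The assumption $m\ge2$ enters only in the last line of the proof of Cor.~\ref{someregular}.
For $m=1$ a leaf can be a single twisted flat, as it is in the flat example.
The lower curvature bound is needed for the existence of the limit spaces and for the uniform constants in Lemma~\ref{shadow}.
Our argument does not decide whether there are complete nonpositively curved examples of unbounded curvature.

\begin{thebibliography}{99}

\bibitem{Anderson} M.~T.~Anderson: {\it Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. {\bf 102} (1990), 429--445.

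\bibitem{AubinCellina} J.-P.~Aubin, A.~Cellina: {\it Differential Inclusions}, Springer, 1984.

\bibitem{Ballmann} W.~Ballmann: {\it Lectures on Spaces of Nonpositive Curvature}, Birkh\"auser, 1995.

\bibitem{Blair76} D.~E.~Blair: {\it On the non-existence of flat contact metric structures}, T\^ohoku Math. J. {\bf 28} (1976), 373--379.

\bibitem{Blair98} D.~E.~Blair: {\it Special directions on contact metric manifolds of negative $\xi$-sectional curvature}, Ann. Fac. Sci. Toulouse Math. (6) {\bf 7} (1998), 365--378.

\bibitem{BlairBook} D.~E.~Blair: {\it Riemannian Geometry of Contact and Symplectic Manifolds}, 2nd ed., Birkh\"auser, 2010.

\bibitem{BH} M.~R.~Bridson, A.~Haefliger: {\it Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{Conley} C.~Conley: {\it Isolated Invariant Sets and the Morse Index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

\bibitem{EKM} J.~B.~Etnyre, R.~Komendarczyk, P.~Massot: {\it Tightness in contact metric 3-manifolds}, Invent. Math. {\bf 188} (2012), 621--657.

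\bibitem{Ferus} D.~Ferus: {\it On the completeness of nullity foliations}, Michigan Math. J. {\bf 18} (1971), 61--64.

\bibitem{Krouglov} V.~Krouglov: {\it Note on the conjecture of D.~Blair in contact Riemannian geometry}, arXiv:1108.0082.

\bibitem{Lotta} A.~Lotta: {\it Non-existence of homogeneous contact metric manifolds of nonpositive curvature}, Tohoku Math. J. {\bf 62} (2010), 575--578.

\bibitem{Olszak} Z.~Olszak: {\it On contact metric manifolds}, T\^ohoku Math. J. {\bf 31} (1979), 247--253.

\bibitem{Zeghib} A.~Zeghib: {\it Subsystems of Anosov systems}, Amer. J. Math. {\bf 117} (1995), 1431--1448.

\end{thebibliography}

\end{document}
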